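\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{mainquestion}{Main Question}

\newcommand{\PRA}{\mathrm{PRA}}
\newcommand{\EA}{\mathrm{EA}}
\newcommand{\IL}{\mathrm{IL}}
\newcommand{\ILM}{\mathrm{ILM}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Last}{\mathrm{Last}}
\newcommand{\C}{\mathcal C}
\newcommand{\N}{\mathbb N}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\sh}{sh}

\title{The interpretability logic of primitive recursive arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the interpretability logic of primitive recursive arithmetic is decidable. Specifically, a modal formula fails to be an interpretability principle of $\PRA$ exactly when it is falsified in a certain kind of finite structure, whose size can be bounded effectively, and every such failure is witnessed by Boolean combinations of $\Sigma_2$ sentences. We realize the finite structures in arithmetic by a self-referential process with descending fragments, like the one behind the universal finite set of Hamkins and Woodin. Since $\PRA$ cannot prove that such a process comes to rest, we allow it to run forever and read off a possible world from the way in which it does so. As an application, we find an interpretability principle that is valid for $\PRA$ but not for Peano arithmetic.
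\end{abstract}

\maketitle

\section{Introduction}

The interpretability logic $\IL(T)$ of a theory $T$ consists of the modal formulas that $T$ proves under every substitution of sentences for the variables, when $A\rhd B$ is read as the assertion that $T+A$ interprets $T+B$. Berarducci~\cite{Ber90} and Shavrukov~\cite{Sha88}, extending the method of Solovay~\cite{Sol76}, proved that the interpretability logic of Peano arithmetic is the system $\ILM$. Visser~\cite{Vis90} proved that for sufficiently strong, sound, finitely axiomatized sequential theories it is the system $\mathrm{ILP}$. Primitive recursive arithmetic is neither essentially reflexive nor finitely axiomatizable, and it falls under neither theorem.

\begin{mainquestion}
What is the interpretability logic of $\PRA$? Is it decidable?
\end{mainquestion}

The problem is discussed in~\cite{Vis98,BV06}; Icard and Joosten~\cite{IJ12} describe it as a major open question of the subject, and it is still listed as open in~\cite{JMV24}. The best lower bound is that of B\'ilkov\'a, de Jongh and Joosten~\cite{BJJ09}, who study Beklemishev's principle and Zambella's principle. These hold for $\PRA$ without holding for all reasonable theories, and both are theorems of $\ILM$. Upper bounds are studied in~\cite{IJ12}.

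We answer the question by means of certain finite structures, called \emph{charts}, which are defined in section~\ref{S.charts}.

\begin{maintheorem}
The logic $\IL(\PRA)$ is decidable. Indeed, there is a computable function $\beta$ such that the following are equivalent for every modal formula $A$.
\begin{enumerate}
\item $A\in\IL(\PRA)$.
\item $\PRA$ proves every instance of $A$ in which the variables are replaced by Boolean combinations of $\Sigma_2$ sentences.
\item $A$ holds in every chart.
\item $A$ holds in every chart of size at most $\beta(A)$.
\end{enumerate}
\end{maintheorem}

The characterization is semantic. We do not offer a short list of axiom schemes, and our bound $\beta$ is not elementary.

The method comes from the universal finite set of Hamkins and Woodin~\cite{HW17}. Their process takes a step when a finite fragment of the theory rules out that very step being the last, and it uses a smaller fragment each time. By reflection, the fragments actually used are nonstandard, and so every permitted step remains consistent. This lets them label finite Kripke frames by sentences. As they point out, the device has its origins in Woodin's universal algorithm~\cite{Woo11} and in Berarducci's construction.

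There are two obstacles to using it in $\PRA$. First, $\PRA$ does not prove that a descending sequence of numbers, enumerated over time, has a last term. We shall therefore assign worlds also to the runs that never stop. Which worlds are available for this purpose is governed by an argument of Zambella and Mints, brought into this subject by Beklemishev and Visser~\cite{BV05}. A run that never stops defines a proper cut, and we use this cut to build interpretations. Second, interpretability over $\PRA$ need not agree with local interpretability (compare Shavrukov~\cite{Sha97}). We control the difference through the delay between the appearance of a proof and that of a cut-free proof, a delay also exploited in~\cite{Vis90}.

In the last section we apply the main theorem to show that $\IL(\PRA)\not\subseteq\ILM$.

\section{Background}

Let us fix notation and collect the classical facts that we need.

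\subsection{The theory and its logic}

Let $\EA$ be elementary arithmetic, finitely axiomatized. Put $F_0(a)=2^a$ and $F_{k+1}(a)=F_k^{(a+1)}(a)$, where the exponent denotes iteration. Let $\Tot(k)$ be the $\Pi_2$ formula asserting that $F_k$ is total, and let
$$T_k=\EA+\Tot(\bar k),\qquad T=\PRA=\bigcup_k T_k.$$
Any axiomatization that $\PRA$ proves equivalent to this one gives the same logic. We write $\Box$ and $\Diamond$ for provability and consistency over $T$. The formula $\varphi\rhd\psi$ asserts that some relative translation carries all theorems of $T+\psi$ to theorems of $T+\varphi$. The $\Sigma_1$ theorem $\varphi\to\psi$ need not be distinguished from any other here: provable implication always entails $\rhd$. Moreover, $\rhd$ is transitive and preserves consistency, and $\varphi\rhd\chi$ and $\psi\rhd\chi$ together give $\varphi\vee\psi\rhd\chi$.

Modal formulas are built from variables with the Boolean connectives and $\rhd$, where $\Diamond A$ abbreviates $\neg(A\rhd\bot)$. A \emph{realization} $A\mapsto A^*$ substitutes sentences for variables and reads $\rhd$ as above.

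All the facts in this section are provable in $T$, with the sentences, cuts and indices ranging over possibly nonstandard objects unless they are said to be fixed. The first is reflection (see~\cite{Bek97}).
\begin{enumerate}
\item[(B1)] For every $k$, the theory $T$ proves that every true $\Sigma_2$ sentence is consistent with $T_k$.
\end{enumerate}

\subsection{Cuts}

A \emph{cut} is a formula that $T$ proves to define a nonempty initial segment closed under successor, addition, multiplication and $\omega_1$. By Solovay's method of shortening, for every provably inductive formula $J$ and every $h$ there is a cut $J'$ such that, provably, a tower of $h$ exponentials over any element of $J'$ lies in $J$. For a $\Sigma_1$ sentence $\sigma$, let $\sigma^J$ assert that $\sigma$ has a witness in $J$. We use the following facts, for which see~\cite{Pud85,Vis91} and~\cite[section~2]{GJ20}.
\begin{enumerate}
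\item[(B2)] Every numeral provably belongs to every cut. If $\sigma$ is a true $\Sigma_1$ sentence, then $\sigma^J$ is provable in each $T_k$ that proves $J$ to be a cut. For instances of a fixed formula, the proof has size elementary in the witness and the other data.
\item[(B3)] (Pudl\'ak) If $\varphi\rhd\psi$ and $K$ is a cut, then there is a cut $J$ such that $\varphi\wedge\sigma^J\rhd\psi\wedge\sigma^K$ for all $\Sigma_1$ sentences $\sigma$.
\item[(B4)] For every cut $J$ we have $\varphi\rhd\varphi\wedge(\Box\neg\varphi)^J$.
\end{enumerate}
The last follows from L\"ob's theorem inside $J$ together with the formalized Henkin construction, which gives $\neg(\Box\neg\psi)^J\rhd\psi$.

\subsection{Cut-free refutations}

Refutations of $T_k+\varphi$ are derivations in the sequent calculus. The \emph{cut rank} of a derivation is the greatest logical depth of a cut formula in it. The theory $T$ proves cut elimination, at the cost of a tower of exponentials of height linear in the cut rank. In particular, fixed lemmas may be used in cut-free refutations at elementary cost, and for instances of a fixed formula, cut-free refutations and Herbrand refutations are elementarily interconvertible (see~\cite{HP93}). Partial truth definitions give the following fact of Pudl\'ak~\cite{Pud85}.
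\begin{enumerate}
\item[(B5)] For a fixed sentence $\varphi$ there is a cut $J$ such that, for every $k$, the theory $T+\varphi$ proves that $T_k+\varphi$ has no cut-free refutation in $J$.
\end{enumerate}

The next two lemmas are also essentially from~\cite{Pud85}. We include the arguments, since we need uniformity in $k$.

\begin{lemma}\label{L.interpret}
Fix a sentence $\psi$, and let $J$ be a cut. Suppose that for all sufficiently large $k$, the theory $T+\varphi$ proves that $T_k+\psi$ has no cut-free refutation in $J$. Then $\varphi\rhd\psi$.
\end{lemma}

\begin{proof}
Let $V$ be the universal Skolem form of $\EA+\psi+\Tot(c)$, including the equality axioms, where $c$ is a new constant. Let $V(n,k)$ consist of its first $n$ closed instances and the sentences $\bar\imath\leq c$ for $i\leq k$. Work in $T+\varphi$. For a suitable shortening $J'$ of $J$, let $Y$ be the class of $k\in J'$ such that $V(n,k)$ is propositionally satisfiable for all $n\in J'$. By hypothesis, each numeral provably belongs to $Y$.

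Call a truth assignment to an initial segment of the atomic sentences \emph{viable} if it extends to one satisfying $V(n,k)$ whenever $n\in J'$ and $k\in Y$. Since these requirements are directed, every viable assignment has a viable extension by one more atom. Always choosing the leftmost, we obtain a coherent assignment on an inductive class of lengths. Shorten this class to a cut closed under the relevant syntactic operations. The closed terms in the cut form a definable model of $V$, in which $c$ is provably above each numeral. This interprets $T+\psi$.
\end{proof}

\begin{lemma}\label{L.godel}
For every sentence $\varphi$ and cut $J$ there is $h$ such that the following holds for all sufficiently large $k$. If $T_k+\varphi$ proves that $T_k+\varphi$ has no refutation of cut rank at most $h$ in $J$, then $T_k+\varphi$ is inconsistent.
\end{lemma}

\begin{proof}
For a suitable shortening $J'$ of $J$, let $\gamma$ assert that $J'$ contains no derivation of $\gamma$ from $T_k+\varphi$ of cut rank at most $h$. Since $h$ and $k$ occur only as numerals, we may choose $h$ well above the depths of $\gamma$, $\varphi$ and $T_k$, independently of $k$. Take $k$ so large that $T_k$ proves the required properties of $J'$, and eliminate cuts from these proofs.

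A derivation $p\in J'$ of $\gamma$ of rank at most $h$ yields a derivation of $\neg\gamma$ of rank at most $h$, which checks $p$ and verifies that $\bar p\in J'$. Its size is elementary in $p$, and so we obtain a refutation in $J$. Thus the hypothesis implies that $T_k+\varphi$ proves $\gamma$. It therefore has a cut-free proof of $\gamma$, and consequently it proves $\neg\gamma$ as well.
\end{proof}

Finally, we use Herbrand's theorem in the form of Kraj\'\i\v cek, Pudl\'ak and Takeuti~\cite{KPT91}. It is obtained from the midsequent of a cut-free proof in a finite universal definitional extension of $T_k$.

\begin{lemma}\label{L.herbrand}
Fix a formula
$$\Theta\ =\ \exists\vec a\,\forall v\,\alpha(\vec a,v)\ \wedge\ \bigwedge_j\forall u\,\exists v\,\beta_j(u,v),$$
where $\alpha$ and the $\beta_j$ are elementary predicates, possibly with numerical parameters. From a cut-free refutation of $T_k+\Theta$ one obtains, by an elementary function, indices $j_1,\dots,j_n$, terms $\tau_i(\vec a,v_1,\dots,v_{i-1})$ and a $T_k$-proof of
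$$\neg\Bigl(\forall v\,\alpha(\vec a,v)\wedge\bigwedge_{i=1}^n\beta_{j_i}(\tau_i,v_i)\Bigr).$$
The terms are built from $F_k$ and a fixed finite stock of elementary functions.
\end{lemma}

\section{Charts}\label{S.charts}

Fix a finite set $\Phi$ of modal formulas closed under subformulas. A \emph{type} is a subset of $\Phi$ respecting the Boolean connectives. A chart has the following data.
\begin{itemize}
\item A finite set $W$ of \emph{worlds}, one of which is the \emph{root} $r$. Every other world $x$ has a type $\tp(x)$.
\item A finite partial order $\sqsubseteq$ of \emph{shapes}. Every world $x$ has a shape $\sh(x)$.
\item A finite set $O$ of \emph{positions}. Every position $o$ has an integer \emph{level} $|o|\geq-1$, a set $E(o)\subseteq W\setminus\{r\}$ and a \emph{profile} $P(o)\subseteq W\times O$. Every world $x$ has a position $o_x$ of nonnegative level, and we write $|x|=|o_x|$, $R[x]=E(o_x)$ and $P_x=P(o_x)$.
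\item For every world $x$, a set $\C_x$ of \emph{conditions}. A condition $g\in\C_x$ is a partial function from $R[x]$ to shapes with $g(z)\sqsubseteq\sh(z)$, together with a profile $P_g\subseteq P_x\cap(\dom g\times O)$.
\end{itemize}

The intended meaning is as follows. A world describes a model of $T$. Its position records some of the $\Sigma_1$ theory of the model, and its shape records some of the $\Sigma_2$ theory. The set $R[x]$ contains the worlds that $x$ thinks consistent, and $(b,o)\in P_x$ means that $b$ remains consistent when the facts recorded in $o$ must be witnessed in any prescribed cut. A condition describes the effect of assuming one more $\Sigma_1$ sentence.

We write $o\leq o'$ if $|o|\leq|o'|$, $E(o)\subseteq E(o')$ and $P(o)\subseteq P(o')$. We write $g\leq g'$ if $\dom g\subseteq\dom g'$, $P_g\subseteq P_{g'}$ and $g'(z)\sqsubseteq g(z)$ for all $z\in\dom g$. For a profile $P$, let $P[o]=\{b\mid(b,o)\in P\}$.

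A condition $g\in\C_x$ is \emph{tight at $z$} if it is minimal among the members of $\C_x$ having $z$ in their domain. In this case $g(z)$ is a \emph{limit shape} of $x$. A set $X$ of worlds \emph{serves} $x$ if every limit shape of $x$ is the shape of a member of $X$.

A formula \emph{occurs} in $X$ if it belongs to the type of a member of $X$. We say that $X$ is \emph{$x$-closed} if, whenever $A\rhd B\in\tp(x)$ and $A$ occurs in $X$, so does $B$. Every set counts as $r$-closed. A \emph{plan} of $x$ is a pair $(g,o)$ with $g\in\C_x$ and
$$|o|<|x|,\qquad E(o)\subseteq\dom g,\qquad P(o)\subseteq P_g.$$
Notice that then $o\leq o_x$.

The data form a \emph{chart} if they satisfy the following requirements.
\begin{enumerate}
\item[(C1)] If $g\in\C_x$ is tight at both $z$ and $z'$, then $g(z)=g(z')$.
\item[(C2)] If $\sh(c)\sqsubseteq\sh(x)$, then $o_c=o_x$. Furthermore, for each $g\in\C_c$, all the sets $P_g[o]$ are $x$-closed, and every $z\in\dom g$ is in the domain of some $g'\leq g$ in $\C_x$.
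\item[(C3)] If $b\in P_x[o]$, then $o_b\leq o$ and $E(o)$ serves $b$. Each $R[x]$ serves all its members, and $R[r]$ serves $r$.
\item[(C4)] If $g\in\C_x$ and $z\in\dom g$, there is $y\in P_g[o_z]$ with $\sh(z)\sqsubseteq\sh(y)$.
\item[(C5)] Each $x$ has a \emph{default} plan $(g,o)$, with $P_g=P_x$ and $E(o)=R[x]$, such that every member of $E(o)$ has the same type as some member of $P_x[o]$.
\item[(C6)] If $x\neq r$ and $A\rhd B\in\Phi\setminus\tp(x)$, then $x$ has a plan $(g,o)$ such that $E(o)$ is $x$-closed, $A$ occurs in $E(o)$ but $B$ does not, and
$$E(o)\subseteq P_x[o],\qquad P_g\subseteq E(o)\times O.$$
\end{enumerate}

A formula $A$ \emph{holds} in a chart for its set of subformulas if it belongs to the type of every world in $R[r]$. The \emph{size} of a chart is the maximum of its levels and its numbers of worlds, shapes and positions. For given $\Phi$, the charts of a given size can be listed effectively.

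\section{Every counterexample yields a chart}

\begin{theorem}\label{T.extract}
There is a computable function $\beta$ such that, if $T\nvdash A^*$ for some realization, then $A$ fails in a chart of size at most $\beta(A)$.
\end{theorem}

The proof occupies this section. The worlds will be sentences, defined by recursion on the number of types that they assert to be consistent. As in the finite model construction of de Jongh and Veltman~\cite{JV90}, it is L\"ob's theorem that makes a finite recursion suffice.

\subsection{The construction}

Fix the realization. For a type $\Delta$, let $\Delta^*$ be the conjunction of the $C^*$ for $C\in\Delta$ and the $\neg C^*$ for $C\in\Phi\setminus\Delta$. Let $N$ be the number of types. Let $H_{\leq h}$ be the $\Sigma_1$ sentence asserting that at least $N-h$ of the sentences $\Delta^*$ are refutable, and let $H_m=H_{\leq m}\wedge\neg H_{\leq m-1}$. Let $\Sm(b,\sigma)$ be the $\Pi_1$ assertion that $\Diamond(b\wedge\sigma^J)$ for every cut $J$.

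Suppose that the finite set $D_{<m}$ of worlds of level below $m$ has been defined. A position \emph{of stage $m$} is a tuple $o=(m,h,E,P)$ with level $h\in\{m-1,m\}$, with $E\subseteq D_{<m}$ and with $P\subseteq Q_h$. Here $Q_{-1}=\emptyset$, and $Q_h$ is the set of pairs $(b,o')$ with $b\in D_{<h}$ and $o'$ a position of level below $h$. Thus the positions of level $m-1$ are defined first, then $Q_m$, and then the positions of stage and level $m$. To $o$ we associate a $\Sigma_1$ sentence $[o]$, the conjunction of
\begin{itemize}
\item $H_{\leq h}$;
\item ``some $T_k+b$ has a cut-free refutation,'' for each $b\in D_{<m}\setminus E$;
\item $\neg\Sm(b,[o'])$, for each $(b,o')\in Q_h\setminus P$.
\end{itemize}

Each level $h<m$ will already have a finite set $S_h$ of $\Sigma_2$ sentences, each written as $G=\exists u\,\forall v\,G_0(u,v)$. For a $\Sigma_1$ formula $\delta(u)$, the sentence ``$\delta$ names a witness for $G$'' is
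$$\exists u\,\delta(u)\ \wedge\ \forall u\,\forall v\,(\delta(u)\to G_0(u,v)).$$
Working in $T$, associate to every $\Sigma_1$ sentence $\sigma$ an object $g_\sigma$ with profile $P_\sigma$, as follows:
\begin{align*}
\dom g_\sigma&=\{z\in D_{<m}\mid\Diamond(z\wedge\sigma)\},\\
g_\sigma(z)&=\{G\in S_{|z|}\mid\exists\delta\ \Box(z\wedge\sigma\to\delta\text{ names a witness for }G)\},\\
P_\sigma&=\{(b,o)\in Q_m\mid\Sm(b,\sigma\wedge[o])\}.
\end{align*}
Shapes will be sets of sentences, ordered by inclusion. So $g_{\sigma\wedge\tau}\leq g_\sigma$. There is a standard finite number of possible values $g$, and for each of them the assertion $g_\sigma\leq g$ is $\Sigma_1$.

Let $S_m$ consist of the following $\Sigma_2$ sentences:
\begin{itemize}
\item $H_m$;
\item $\Diamond b$ for $b\in D_{<m}$, and $\Sm(b,[o])$ for $(b,o)\in Q_m$, and their negations;
\item $\exists\sigma\,(z\in\dom g_\sigma\wedge g_\sigma\leq g)$, for every $z\in D_{<m}$ and possible value $g$;
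\item $\exists\sigma\,(b\in P_\sigma[o]\subseteq Y)$, for every $(b,o)\in Q_m$ and $Y\subseteq D_{<m}$.
\end{itemize}
A world $x$ of level $m\leq N$ is a conjunction, consistent with $T$, of $H_m$, some $\Delta^*$, and one of $G$ and $\neg G$ for each $G\in S_m$. Its type is $\Delta$, and its shape is the set of sentences in $S_m$ that it affirms. Its position is $(m,m,E,P)$, where $E$ and $P$ record which of the sentences $\Diamond b$ and $\Sm(b,[o])$ it affirms. The theory $T$ proves that exactly one world holds. By cut elimination, it also proves $x\to[o_x]$.

By a \emph{model of $x$} we mean a model of $T+x$. Add a root $r$ of level $N+1$, with a new shape incomparable to the others, whose only model is declared to be $\N$ and whose position is read off from $\N$. For every world $x$, let $\C_x$ consist of all values $g_\sigma$ computed at level $|x|$ in models of $x$. These are conditions, since if $z\wedge\sigma$ is consistent and implies $G$, then $z$ affirms $G$.

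If $g\in\C_x$ is tight at $z$, then $g$ has the form $g_\sigma$ in \emph{every} model of $x$. Indeed, $x$ affirms that some $g_\sigma\leq g$ has $z$ in its domain, and minimality gives equality.

The size of this structure is bounded by a computable function of $\Phi$. If $T\nvdash A^*$, then the type of some world omits $A$, and all worlds other than $r$ lie in $R[r]$. It remains to verify (C1)--(C6).

\subsection{Limit shapes}

The next lemma is our version of the Zambella--Mints argument. The induction that it uses is available only along a cut.

\begin{lemma}\label{L.limit}
There is a cut $I$ with the following property. If $o$ has stage at least $|b|$ and some model of $b$ satisfies $[o]^I$, then $E(o)$ serves $b$.
\end{lemma}

\begin{proof}
Let $I_0$ be the class of $n$ such that every $\Pi_1$-definable set, with parameters, that contains $0$ and is closed under successor below $n$ also contains $n$. This class is inductive, and $I$ will be a shortening of it.

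Suppose that $g\in\C_b$ is tight at $z$, and that no member of $E(o)$ has shape $\lambda=g(z)$. Let
$$\Theta=\bigwedge_{G\in\lambda}G\ \wedge\bigwedge_{G\in S_{|z|}\setminus\lambda}\neg G.$$
We have $H_{|z|}\in\lambda$, since a conjunction of a $\Sigma_1$ and a $\Pi_1$ sentence has its witness named by the $\Sigma_1$ part. So $T$ proves that $\Theta$ implies the disjunction of the worlds of shape $\lambda$.

Work in a model of $b$ satisfying $[o]^I$. All these worlds have cut-free refutations in $I$. Lemma~\ref{L.herbrand} therefore applies to some $T_k+\Theta$, and if $I$ is short enough, it yields a length $n\in I_0$. One $I$ suffices for all of the finitely many possible $\Theta$.

Choose $\sigma$ with $g_\sigma=g$. Let $\delta(\vec a)$ name witnesses for the sentences in $\lambda$, provably from $z\wedge\sigma$. For $i\leq n$, consider the $\Sigma_1$ sentence
$$\rho_i\ =\ \sigma\wedge\exists\vec a,v_1,\dots,v_i\,\Bigl(\delta(\vec a)\wedge\bigwedge_{l=1}^i\beta_{j_l}(\tau_l,v_l)\Bigr).$$
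Then $z\wedge\rho_0$ is consistent and $z\wedge\rho_n$ is not. Since $n\in I_0$, there is $i<n$ such that $z\wedge\rho_i$ is consistent and $z\wedge\rho_{i+1}$ is not. Let $\delta'(u)$ assert that $u$ is the value of $\tau_{i+1}$ at some witnesses for $\rho_i$. Provably from $z\wedge\rho_i$, this formula names a witness for the sentence $G\notin\lambda$ with index $j_{i+1}$. So $g_{\rho_i}$ is strictly below $g$ and has $z$ in its domain, contrary to tightness.
\end{proof}

\subsection{Verification of the requirements}

Let $x$ have level $m$. Arguments about $g_\sigma$ take place in a model of $x$. We shall repeatedly use the following observation: if for every cut $J$ some member $b$ of a standard finite set satisfies $\Diamond(b\wedge\sigma^J)$, then one member does so for all $J$. Otherwise, we could intersect the finitely many offending cuts.

\emph{Requirement} (C1). Let $g=g_\sigma$ be tight at $z$ and $z'$, and let $\delta$ show that $G\in g(z)$. Put $\sigma'=\sigma\wedge\exists u\,\delta(u)$. Then $z\in\dom g_{\sigma'}$, and so $g_{\sigma'}=g$. Let $\chi$ be the $\Pi_1$ sentence $\forall u\,\forall v\,(\delta(u)\to G_0(u,v))$. The domain of $g_{\sigma'\wedge\neg\chi}$ omits $z$, and so by tightness at $z'$ it omits $z'$. Thus $z'\wedge\sigma'$ proves that $\delta$ names a witness for $G$. Taking $G=H_{|z|}$ shows that $|z|=|z'|$, and then in general $G\in g(z')$. By symmetry, $g(z)=g(z')$.

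\emph{Requirement} (C2). We first show that $P_\sigma[o]$, computed in a model of $x$, is $x$-closed. Suppose that $A\rhd B\in\tp(x)$ and that $A$ occurs in $P_\sigma[o]$. By (B3), the sentence $B^*\wedge(\sigma\wedge[o])^K$ is consistent for every cut $K$. Since $[o]$ implies $H_{\leq m-1}$, the observation shows that $B$ occurs in $P_\sigma[o]$.

Now suppose that $\sh(c)\subseteq\sh(x)$. The first two kinds of sentences in $S_m$ give $o_c=o_x$, and the third provides the conditions $g'\leq g$. The fourth shows that, for $g\in\C_c$, the set $P_g[o]$ is a union of sets $P_\sigma[o]$ computed in a model of $x$. So it is $x$-closed.

\emph{Requirement} (C3). If $b\in P_x[o]$, then a model of $x$ thinks that $b\wedge[o]^I$ is consistent, and so it really is consistent. The definition of $[o]$ gives $o_b\leq o$, and lemma~\ref{L.limit} shows that $E(o)$ serves $b$. If $b\in R[x]$, then $b\wedge[o_x]^I$ is consistent by (B2), and the lemma applies again. Lastly, $\N$ satisfies $[o_r]^I$.

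\emph{Requirement} (C4). Suppose that $z\in\dom g_\sigma$. Let $G$ be the conjunction of $\sh(z)$, and let $\tau=\sigma\wedge[o_z]$. Then $G\wedge\tau$ is consistent. If $G\wedge\tau^J$ were refutable, say in $T_k$ with $k$ large, then by (B2) the theory $T+\tau$ would prove that $T_k$ refutes $G$, and by (B1) it would refute $G$. So $G\wedge\tau^J$ is consistent for every $J$, and the observation provides $y$.

\emph{Requirement} (C5). Write $H=H_{\leq m-1}$. In a model of $x$, for every type $\Delta$ and cut $J$, we have
\begin{equation}\label{E.lob}
\Delta^*\rhd\Delta^*\wedge H^J.
\end{equation}
This is trivial if $x=r$ or $\Delta^*$ is refutable. Otherwise it follows from (B4), since the $N-m$ refutable types provably have refutations in $J$. Now take $g=g_\top$ and $o=(m,m-1,R[x],P_x\cap Q_{m-1})$. The conjuncts of $[o]$ other than $H$ are true, and hence provably witnessed in every cut. By (\ref{E.lob}) and the observation, every consistent type is the type of a member of $P_x[o]$.

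\emph{Requirement} (C6). Work in a model of $x$, so that $A^*\rhd B^*$ fails. Let
$$X=\{b\in D_{<m}\mid\text{there is no cut $J$ with }b\rhd B^*\vee\neg H^J\}.$$
A single cut $J_0$ works for all $b\in D_{<m}\setminus X$. If $C\in\Phi$ does not occur in $X$, then $C^*\rhd B^*\vee\neg H^{J_0}$, because $C^*\wedge H$ implies the disjunction of those $b$. It follows that $X$ is $x$-closed. Clearly $B$ does not occur in $X$. If $A$ did not occur either, then (B3) would give $A^*\wedge H^J\rhd B^*$ for some $J$, and (\ref{E.lob}) would give $A^*\rhd B^*$. So $A$ occurs in $X$.

Let $\sigma_k$ assert that for each $b\in D_{<m}\setminus X$ there is $j\leq k$ such that $T_j+b$ has a cut-free refutation. We claim that
\begin{equation}\label{E.critical}
\text{for every $z\in X$ and cut $J$ there is $k$ with }\Diamond(z\wedge H^J\wedge\sigma_k^J).
\end{equation}
Otherwise, lemma~\ref{L.interpret}, applied to a shortening of $J$, shows that $z\wedge H^J$ interprets the disjunction of $D_{<m}\setminus X$. Then $z\rhd B^*\vee\neg H^{J\cap J_0}$, contrary to $z\in X$.

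The conditions $g_{\sigma_k}$ increase with $k$ and have a standard finite number of possible values. Let $g$ be the eventual value. By (\ref{E.critical}) we have $X\subseteq\dom g$, and by (B5) we have $P_g\subseteq X\times O$. Put
$$o=(m,\ m-1,\ X,\ P_g\cap Q_{m-1}).$$
Then $(g,o)$ is a plan, and it remains to show that $X\subseteq P_x[o]$.

Given $z\in X$ and a cut $J$, apply (\ref{E.critical}) to a sufficiently short $J'$, obtaining $k$. It suffices to see that $H^{J'}\wedge\sigma_k^{J'}$ provably implies $[o]^J$. Only the third kind of conjunct is in question. If $(b,o')\in Q_{m-1}\setminus P_g$, then there are a cut $K$ and a refutation $q$ of $b\wedge\sigma_k^K\wedge[o']^K$. The numerals for $k$, $K$ and $q$ provably lie in $J'$. From these and a witness for $\sigma_k$ in $J'$, fact (B2) produces a refutation of $b\wedge[o']^K$ by a fixed elementary function. Hence $\neg\Sm(b,[o'])$ has a witness in $J$. This proves theorem~\ref{T.extract}.\qed

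\section{The process}\label{S.process}

We turn to the converse. Fix a chart, together with a choice of the plans in (C5) and (C6). We describe a process running at times $t=0,1,2,\dots$, in which all unspecified choices are made by a fixed ordering.

\subsection{States and announcements}

At each time the process has a \emph{state}, a finite list of \emph{entries}. An entry carries a world, its place in the list and its time of birth. Every entry except the last also carries a number, its \emph{budget}. The shapes of the worlds increase weakly along the list, and so by (C2) they have a common position, the \emph{current position}. At time $0$ there is one entry, with world $r$.

The state changes only when a final segment is replaced by newborn entries. Thus each entry lives for an interval of time. The entries standing immediately after it during its life are its \emph{children}. The state can be changed by a \emph{jump}, a \emph{slide} or a \emph{flash}. Jumps and slides are called \emph{moves}.

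The process may also make an \emph{announcement} $\theta=(e,A\rhd B)$, where $e$ is a living entry with a nonroot world whose type omits $A\rhd B\in\Phi$. Let $(g_\theta,o_\theta)$ be the corresponding plan from (C6), and fix $z_\theta\in E(o_\theta)$ whose type contains $A$. The announcement remains in force until the next jump, and meanwhile the state does not change. A time at which no announcement is in force is \emph{ordinary}.

The \emph{current plan} is the announced plan, if there is one, and otherwise the default plan of the first world in the state. If $(g,o)$ is the current plan at time $t$, we write $E(t)=E(o)$.

We shall associate a sentence $\varphi_\theta$ with each $\theta$. A \emph{challenge} to $\theta$ at time $t$ is a refutation of $T_j+\varphi_\theta$, with code at most $t$, for some ordinary time $j<t$. While $\theta=(e,A\rhd B)$ is in force, an ordinary time $k$ is \emph{restricted} if $e$ was alive at time $k$ and either
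\begin{itemize}
\item $e$ is the last entry; or
\item there is a challenge to $\theta$ whose cut rank is at most the birth time of the child of $e$ that was alive at time $k$.
\end{itemize}
The restricted times form a final segment of the ordinary times so far, and this segment grows as challenges of lower cut rank appear.

Each ordinary time $k$ has a \emph{record} and a \emph{promise} $\pi_k$. If $k$ is restricted, its record is the part of the state at time $k$ from $e$ onward, and $\pi_k=g_\theta$. Otherwise its record is that entire state, and $\pi_k$ is the condition in the default plan of its first world. The record and promise are frozen at the first jump after $k$, and from then on we no longer call $k$ restricted.

Two times \emph{agree to depth} $j\geq1$ if they have the same promise and the same first $j$ entries in their records. Any two agree to depth $0$. If two times agree to depth $j$, then so do all ordinary times between them.

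\subsection{Moves and flashes}

A move $(z,k)$ has a \emph{target} $z\in W$ and a \emph{rank} $k$. The rank is used both as an earlier ordinary time and as the index of the fragment $T_k$. Suppose that the record of $k$ has worlds $c_1,\dots,c_d$. After the move, the process will hold conditions
$$\pi_k\geq g_1\geq\dots\geq g_d,\qquad\text{with }g_i\in\C_{c_i}\text{ tight at }z,$$
and the worlds in its state will be
$$\ell_1,\ \dots,\ \ell_d,\ z,\ y.$$
Here $\sh(\ell_i)=g_i(z)$, and $y\in P_{g_d}[o_z]$ is provided by (C4). We call the first $d$ entries \emph{limit entries} and the next one the \emph{target entry}.

A jump $(z,k)$ is \emph{legal} if, for the current plan $(g,o)$, we have $z\in P_{\pi_k}[o]$, and also $z\in E(o)$ in case $k$ is restricted.

A slide $(z,k)$ requires that no announcement be in force and that $k$ be smaller than the rank of the previous move. Let $j$ be the greatest depth to which $k$ agrees with that rank. The slide is \emph{legal} if $z\in P_{g_j}[o]$, where $o$ is the current position, $g_j$ is the condition held at present, and $g_0$ means $\pi_k$.

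To carry out a jump, put $i=j=0$. To carry out a slide, let $i\leq j$ be largest such that $g_1,\dots,g_i$ are all tight at $z$. Keep these conditions and the first $i$ entries, whose shapes remain correct by (C1). If $i<j$, replace $g_{i+1}$ by a strictly smaller member of $\C_{c_{i+1}}$ that is tight at $z$. Choose the remaining conditions successively by (C2), starting below $\pi_k$ if necessary. All entries after the first $i$ are newborn, with budgets assigned as follows.
\begin{itemize}
\item A limit entry in place $h<d$ inherits the budget of the $h$th entry in the record of $k$.
\item The limit entry in place $d$ has budget $k$.
\item The target entry has budget $t-1$, where $t$ is the present time.
\end{itemize}
The world of a new limit entry with budget $b$ is chosen in $E(b)$. We check below that this is possible.

After a move of rank $k$ at time $t$, there is a flash at each of the times $F_k^{(i)}(t)$ for $1\leq i\leq t$, provided that no move or announcement has intervened. A flash replaces the last entry by a newborn entry with the same world.

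\subsection{The self-reference}

Call a move \emph{final} if no move or announcement follows it. Let $\Last(z,k,n)$ be the $\Sigma_2$ assertion that $(z,k)$ is made as the final move, at a time at least $n$. Let $\Last_\theta(z,k,n)$ assert in addition that this move is a jump ending the announcement $\theta$. Let $\varphi_\theta$ assert that there is a final move, that it is a jump to $z_\theta$ ending $\theta$, and that flashes occur at unboundedly many times.

A move $(z,k)$ is \emph{called} at time $t$ if, for some $n\leq t$, there is a $T_k$-proof with code at most $t$ of $\neg\Last(z,k,n)$, or of $\neg\Last_\theta(z,k,n)$ where $\theta$ is in force. This is the rule that we take from the universal finite set: a move is wanted when its own fragment proves that it will not be the last.

At each time $t>0$ the process performs the first applicable instruction, if any.
\begin{enumerate}
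\item If no announcement is in force and some possible announcement has a challenge, make such an announcement.
\item If some legal jump is called, make one of least rank.
\item If some legal slide is called, make one of least rank.
\item If a flash is due, perform it.
\end{enumerate}
The fixed-point lemma removes the circularity from this definition, and the run up to time $t$ is an elementary function of $t$.

\subsection{Basic properties}

\begin{lemma}\label{L.basic}
The theory $\EA$ proves that the instructions can always be carried out, and it proves the following, for some standard number $M$.
\begin{enumerate}
\item The current position and the set $E(t)$ decrease weakly with time.
\item For ordinary times $k\leq k'$, we have $P_{\pi_{k'}}\subseteq P_{\pi_k}$. If $k$ is not at present restricted, then $P_{\pi_k}$ contains the profile of the current position.
\item There are at most $M$ jumps, at most $M$ entries in any state, and at most $M$ entries that ever stand in the first place.
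\item An entry with budget $b$ has at most $M(b+2)$ children.
\end{enumerate}
\end{lemma}

\begin{proof}
By (C3), (C5) and (C6), every $E(t)$ serves all its members. By (C3) and (C4), the world $y$ of a last entry is served by $R[y]$. We maintain that the world of an entry with budget $b$ is served by $E(b)$. For a target entry this follows from legality and (C3). For a limit entry, it holds because the world belongs to $E(b)$. These facts, applied to the entries in the record of $k$, provide the worlds $\ell_i$ required at a move.

Statement (1) follows from (C3) and the definition of a plan. For (2), if $k$ has never been restricted, then $P_{\pi_k}$ is the profile of the position at time $k$. If $k$ is restricted by $\theta$, then so are all later ordinary times before the next jump, and after that jump the profile of the current position is contained in $P(o_\theta)\subseteq P_{g_\theta}$.

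A jump lowers the level, and a slide does not raise it. So the number of jumps is at most $|r|$. The rank of any move precedes the most recent jump, counting the move itself, and so after $n$ jumps the state has length at most $2n+1$.

Let $L$ bound the sizes of the sets $\C_x$. Each first entry contributes at most two classes of times under agreement to depth $1$. Between consecutive jumps, the ranks descend through the classes already frozen. Within one class, a new first entry is born only when $g_1$ strictly decreases, and so each class accounts for at most $L$ first entries. Statement (3) follows by induction on the number of jumps.

For (4), a target entry with budget $b$ sees at most $b+1$ flashes. A limit entry in place $d$ acquires a child only at a move, and the ranks of these moves descend from its budget. Consider a limit entry in place $i<d$. During its life, the records of the ranks all have the same $i$th entry $e$, whose budget it shares. The ranks descend through the lifetimes of the children of $e$. Within each such lifetime, our entry acquires a further child only when $g_{i+1}$ strictly decreases. So it has at most $L$ times as many children as $e$. Since $e$ was born before the most recent jump, induction again gives the bound.
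\end{proof}

Call an entry \emph{immortal} if it is never removed. By (3), there is provably an immortal entry in the first place, and hence a last immortal entry in the list. No induction is needed for this, because $M$ is standard. We call this entry the \emph{outcome}, and we let $L_x$ assert that its world is $x$. Each $L_x$ is a Boolean combination of $\Sigma_2$ sentences, and $T$ proves that exactly one of them holds. Notice that $\varphi_\theta$ implies $L_{z_\theta}$.

If the outcome is not a last entry, then each of its children is followed by another. So the formula ``the outcome is a last entry or has at least $a$ children'' is inductive in $a$. By (4) and shortening, we may fix a cut $K$ such that $T$ proves
\begin{equation}\label{E.cut}
\text{if the outcome has a budget, then this budget lies above $K$.}
\end{equation}

\begin{lemma}\label{L.calls}
There is an elementary function $f$ for which $T$ proves the following.
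\begin{enumerate}
\item If $Z\subseteq W$ and $p$ is a cut-free refutation of $T_k+\bigvee_{z\in Z}L_z$, then every move $(z,k)$ with $z\in Z$ is called at all times from $f(p)$ on.
\item If $p$ is a cut-free refutation of $T_k+\varphi_\theta$, then $(z_\theta,k)$ is called at all times from $f(p)$ on at which $\theta$ is in force.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi(a)$ be the $\Pi_1$ assertion that $(z,k)$ is made at time $a$ and is final. For statement (2), take $z=z_\theta$ and add that the move ends $\theta$. Consider the sentence
$$\exists a\,\chi(a)\ \wedge\ \forall u\,\exists v\,(v>u\wedge\text{there is a flash at time }v).$$
It implies $L_z$, or respectively $\varphi_\theta$. So lemma~\ref{L.herbrand} provides terms $\tau_i$ and a $T_k$-proof that, if $\chi(a)$ holds, there are no flash times $v_1,\dots,v_n$ with $v_i>\tau_i(a,v_1,\dots,v_{i-1})$ for all $i$.

For some $q$ elementary in $p$, each $\tau_i$ is provably smaller than $F_k^{(q)}$ applied to the maximum of its arguments. If $\chi(a)$ holds and $a\geq nq$, then the numbers $v_i=F_k^{(iq)}(a)$ are flash times of the forbidden kind. The theory $T_k$ proves that they exist, since $n$ and $q$ are numerals. We thus obtain a $T_k$-proof of $\neg\Last(z,k,nq)$, or respectively of $\neg\Last_\theta(z,k,nq)$, with size elementary in $p$.
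\end{proof}

\begin{lemma}\label{L.rank}
The theory $T$ proves that every announcement ends in a jump. It also proves that for every $n$, it is provable in $T$ that the final move, if any, has rank above $n$. In the standard model there are no moves or announcements.
\end{lemma}

\begin{proof}
An announcement $\theta$ is made because some $T_j+\varphi_\theta$ has a refutation, with $j$ ordinary. Eliminate cuts. By lemma~\ref{L.calls}, the jump $(z_\theta,j)$ is eventually called, unless $\theta$ has already ended. This jump is legal as long as $j$ is unrestricted, by (C6) and lemma~\ref{L.basic}(2). We must also allow for $j$ being restricted, and here we complete the definition of legality with the following convention, which is in force throughout: \emph{when $k$ is restricted, the test $z\in P_{\pi_k}[o]$ for a jump is made with the promise that $k$ had before it became restricted.} By (C6), the legal targets at a restricted rank are then exactly the members of $E(o_\theta)$. They belong to $\dom g_\theta$ and to $P_x[o_\theta]$, where $x$ is the announcing world, which is all that lemma~\ref{L.basic} uses. So the jump $(z_\theta,j)$ is legal in either case, and some jump is made.

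If the final move has rank $k\leq n$, then it was called because $T_k$ refutes a true $\Sigma_2$ sentence. This contradicts (B1). In the standard model, if there were any move, then there would be a final one, since there are finitely many jumps and slides lower the rank.
\end{proof}

To summarize the rule for jumps: if $(g,o)$ is the current plan, then the set of legal targets at rank $k$ is
\begin{equation}\label{E.legal}
E(o)\ \text{ if $k$ is restricted},\qquad P_{\pi_k}[o]\ \text{ otherwise}.
\end{equation}
By lemma~\ref{L.basic}(2) and (C6), this set decreases weakly as $k$ increases.

\section{Proof of the main theorem}

We now show that the sentences $L_x$ realize the chart. In the next three lemmas, fix a world $x\neq r$ and reason in $T+L_x$. Let $e$ be the outcome and $s$ its time of birth. A jump removes every entry, and so there are no jumps after $s$. By lemma~\ref{L.rank}, all times from $s$ on are ordinary. Also $E(s)=R[x]$. We shall freely use that the run up to any given time is provably what it is.

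\begin{lemma}\label{L.box}
We have $\Box\bigvee_{u\in R[x]}L_u$.
\end{lemma}

\begin{proof}
Argue under the box, where we know that a move has been made. If the outcome is a limit entry with budget $b$, then $b>s$ by (\ref{E.cut}), and its world lies in $E(b)\subseteq R[x]$. Otherwise there is a final move, whose rank $k$ exceeds $s$ by lemma~\ref{L.rank}. The world of the outcome then lies in $\dom\pi_k\subseteq E(k)\subseteq R[x]$.
\end{proof}

\begin{lemma}\label{L.positive}
Suppose that $A\rhd B\in\tp(x)$, that $u\in R[x]$ and that $A\in\tp(u)$. Let $\psi$ be the disjunction of the $L_z$ with $z\in R[x]$ and $B\in\tp(z)$. Then $L_u\rhd\psi$.
\end{lemma}

\begin{proof}
We shall apply lemma~\ref{L.interpret} with a shortening $J$ of $K$ that depends only on $s$. Let $k\geq s$. If $e$ is a last entry, put $n=k$. Otherwise, let $n>k$ be a time by which the child of $e$ alive at time $k$ has been removed.

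Provably, any entry alive both at time $k$ and at a time at least $n$ is $e$ or precedes $e$ in the list. Its shape is therefore below $\sh(x)$. This applies to the entry of any announcement that restricts $k$. It also applies to any entry shared by the records of $k$ and of a rank above $n$. Hence, by (C2), the sets $P_{\pi_k}[o]$ are always $x$-closed subsets of $R[x]$. So is the set of legal slide targets at rank $k$, whenever the previous rank exceeds $n$.

Now argue in $T+L_u$, and suppose that $T_k+\psi$ has a cut-free refutation $p\in J$. By lemma~\ref{L.calls}, from some time $t_1>n$ on, elementary in $p$ and $n$, all moves $(z,k)$ with $z\in R[x]$ and $B\in\tp(z)$ are called. Consequently:
\begin{itemize}
\item[$(\dagger)$] After time $t_1$, if the legal jump targets or the legal slide targets at rank $k$ form an $x$-closed set in which $A$ occurs, then one of those moves is called.
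\end{itemize}

We claim that $u\notin E(t)$ for some $t\in K$. Call a time \emph{quiet} if no jump or announcement is made then. All but at most $2M$ times are quiet. Let $t_2$ be the first quiet time after $t_1$. If $k$ is then restricted by an announcement whose entry precedes $e$, that announcement has a challenge of cut rank at most $s$. By cut elimination and lemma~\ref{L.calls}, it ends within a tower of exponentials over $t_2$ of height linear in $s$. In this case, replace $t_2$ by the first quiet time after that jump. We choose $J$ short enough to ensure that $t_2\in K$ in either case.

At time $t_2$, then, either $k$ is unrestricted, or it is restricted by an announcement of $e$ itself. Let $(g,o)$ be the current plan, and suppose that $u\in E(o)$. In the first case, $A$ occurs in $P_{\pi_k}[o]$, by (C5), (C6) and lemma~\ref{L.basic}(2). In the second case, the set of legal jump targets is $E(o)$, which is $x$-closed by (C6). Either way, $(\dagger)$ contradicts the quietness of $t_2$. This proves the claim.

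By (\ref{E.cut}), if the outcome has budget $b$, then $b>t_2$ and $u\notin E(b)$. So the outcome is not a limit entry. Thus there is a final move, and its rank $k'$ exceeds $n$. There are three cases.

Suppose that the outcome is the last entry. Then $u\in P_{g_d}[o]$, where $o$ is the current position. We have $P_{g_d}\subseteq P_{g_j}$ for $1\leq j\leq d$, and $P_{g_d}\subseteq P_{\pi_{k'}}\subseteq P_{\pi_k}$. So after the final move, $u$ is always a legal slide target at rank $k$. By $(\dagger)$, the move was not final after all.

Suppose that the outcome is the target entry of a slide $(u,k')$. This slide was made at time $b+1>t_1$. The time $k$ agrees with the previous rank to no greater depth than $k'$ does, and so $u$ was also a legal target at rank $k$. By $(\dagger)$, a slide of rank smaller than $k'$ should have been made.

Suppose finally that the outcome is the target entry of a jump $(u,k')$, again made at time $b+1>t_1$. Since $u\notin E(b)$, the time $k'$ was not restricted, and hence neither was $k$. So $u\in P_{\pi_{k'}}[o]\subseteq P_{\pi_k}[o]$, where $o$ is the position in the plan then current. By $(\dagger)$, a jump of smaller rank should have been made.

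Thus $T+L_u$ proves that there is no such $p$, and lemma~\ref{L.interpret} applies.
\end{proof}

\begin{lemma}\label{L.negative}
Suppose that $A\rhd B\in\Phi\setminus\tp(x)$. Let $\theta=(e,A\rhd B)$, let $X=E(o_\theta)$, and let $\psi=\bigvee_{z\notin X}L_z$. Then $\varphi_\theta\rhd\psi$ fails.
\end{lemma}

\begin{proof}
Let $\sigma_h$ be the $\Sigma_1$ sentence asserting that at some time, $\theta$ is in force and has a challenge of cut rank at most $h$. We first show that
\begin{equation}\label{E.trap}
\Box(\sigma_h^K\to\neg\psi)\qquad\text{for every }h.
\end{equation}
If $e$ is a last entry, put $n=s$. Otherwise, choose $n\geq s$ such that the child of $e$ alive at time $n$ was born no earlier than $h$.

Argue under the box, and let $t\in K$ be a time as in $\sigma_h$. The announcement ends in a jump after $t$, at which all earlier ordinary times from $n$ on are restricted. From then on $\pi_n=g_\theta$, and so $P_{\pi_k}\subseteq X\times O$ for all ordinary $k\geq n$.

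If the outcome is a limit entry, then its budget $b$ exceeds $t$, and its world lies in $E(b)\subseteq E(t)=X$. Otherwise, there is a final move after $t$, with rank $k>n$. The world of the last entry lies in some $P_{\pi_k}[o]$, and hence in $X$. The same is true of the target, unless the move is a jump at a restricted rank, in which case the target lies in $E(t)=X$ by (\ref{E.legal}). This proves (\ref{E.trap}).

Now suppose that $\varphi_\theta\rhd\psi$. By (B3) and (\ref{E.trap}), there is a cut $J$ such that
\begin{equation}\label{E.nosmall}
\Box\neg(\varphi_\theta\wedge\sigma_h^J)\qquad\text{for every }h.
\end{equation}
Take a sufficiently short cut $J'\subseteq J\cap K$. For any $h$ and all sufficiently large $k$, we may argue in $T_k+\varphi_\theta$ as follows. Suppose that $p\in J'$ is a refutation of $T_k+\varphi_\theta$ of cut rank at most $h$, and put $t=p+k+s+1$. The outcome is the target entry of the jump ending $\theta$, and so by (\ref{E.cut}) this jump occurs after $t$. The entry $e$ lives until that jump, and $p$ is a challenge to $\theta$ at time $t$. By the first instruction, some announcement is in force at time $t$, and it can only be $\theta$. Hence $\sigma_h^J$ holds.

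Choose $h$ for $\varphi_\theta$ and $J'$ by lemma~\ref{L.godel}. By (\ref{E.nosmall}), for all large $k$ the theory $T_k+\varphi_\theta$ proves that it has no refutation of cut rank at most $h$ in $J'$. So it is inconsistent. But then $\theta$ eventually has a challenge, and since $e$ is immortal, an announcement is made after time $s$. This is impossible, as all those times are ordinary.
\end{proof}

\begin{proof}[Proof of the main theorem]
The implications $(1)\to(2)$ and $(3)\to(4)$ are immediate, and $(4)\to(1)$ is theorem~\ref{T.extract}.

For $(2)\to(3)$, suppose that $A$ fails in a chart. Run the process of section~\ref{S.process} for that chart, and let $p^*$ be the disjunction of the $L_x$ with $p\in\tp(x)$. We claim that for every $C\in\Phi$ and $x\neq r$, the theory $T+L_x$ proves $C^*$ if $C\in\tp(x)$, and proves $\neg C^*$ otherwise.

The claim is proved by induction on $C$, and only the case $C=D\rhd D'$ needs comment. By lemma~\ref{L.box} and the induction hypothesis, $T+L_x$ proves that $D^*$ is provably equivalent to the disjunction of the $L_u$ with $u\in R[x]$ and $D\in\tp(u)$, and likewise for $D'$. If $C\in\tp(x)$, then lemma~\ref{L.positive} gives $C^*$. If not, take $\theta$ and $\psi$ as in lemma~\ref{L.negative}. Since $\varphi_\theta$ provably implies $D^*$, and $D'^*$ provably implies $\psi$, that lemma gives $\neg C^*$.

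Let $(g,o)$ be the default plan of the root. By (C5), there is $z\in P_r[o]$ whose type omits $A$. If $T$ refuted $L_z$, then by lemma~\ref{L.calls} a legal jump would be called in the standard model, contrary to lemma~\ref{L.rank}. So $T+L_z$ is consistent, and it proves $\neg A^*$. Thus (2) fails.

Since statement (4) is decidable, so is $\IL(\PRA)$.
\end{proof}

\section{A principle beyond ILM}

It is known that $\ILM\not\subseteq\IL(\PRA)$; see~\cite{BJJ09}. The inclusion $\IL(\PRA)\subseteq\ILM$ is stated as an upper bound in~\cite{IJ12}. The following theorem shows that this inclusion fails as well, so that the two logics are incomparable. Its proof uses only the half of the main theorem provided by theorem~\ref{T.extract}.

\begin{theorem}
Let $U=\Diamond\top\wedge(\top\rhd p)$ and $V=\Diamond\top\wedge(\top\rhd q)$. The formula
$$\Diamond\bigl(\Diamond\Diamond\top\wedge(\Diamond\top\rhd U)\wedge(\Diamond\top\rhd V)\bigr)\ \to\ \Diamond(U\wedge V)$$
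belongs to $\IL(\PRA)$ but not to $\ILM$.
\end{theorem}

\begin{proof}
In any chart, a formula $\Diamond C\in\Phi$ belongs to $\tp(x)$ just in case $C$ occurs in $R[x]$. One direction follows from (C6), and the other from (C5) and (C2).

Suppose that the antecedent belongs to $\tp(w)$, as witnessed by $x\in R[w]$. Choose $g\in\C_x$ minimal among the conditions in whose domain $\Diamond\top$ occurs, say at $z$. Then $g$ is tight at every world in its domain whose type contains $\Diamond\top$. By (C4), the formula $\Diamond\top$ occurs in $P_g[o_z]$. This set is $x$-closed, and so it has members $z_1$ and $z_2$ whose types contain $U$ and $V$, respectively.

By (C1), we have $g(z_1)=g(z_2)$, and by (C3) some $\ell\in R[w]$ has this shape. It has the same position as $z_1$, and so $\Diamond\top\in\tp(\ell)$. Suppose that $\top\rhd p\notin\tp(\ell)$, and let $(g',o')$ be the plan given by (C6). By (C4), some set $P_{g'}[o'']$ is nonempty. It is contained in $E(o')$, where $p$ does not occur. But it is $z_1$-closed by (C2), a contradiction. The same argument applies to $q$ and $z_2$. So $U\wedge V\in\tp(\ell)$, and the consequent belongs to $\tp(w)$. Hence the formula is in $\IL(\PRA)$.

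For the second assertion, recall from~\cite{JV90} that $\ILM$ is sound for the finite Veltman frames in which $yS_xzRu$ implies $yRu$. Take the four layers
$$\{w\},\qquad\{x\},\qquad\{y_1,y_2\},\qquad\{u_1,u_2\},$$
with each world accessing all later layers. Let the relations $S$ be the least ones making a Veltman frame in which
$$y_1\,S_x\,y_2\,S_x\,y_1,\qquad u_2\,S_{y_1}\,u_1,\qquad u_1\,S_{y_2}\,u_2.$$
This frame satisfies the condition for $\ILM$. Make $p$ true only at $u_1$ and $q$ only at $u_2$. Then $U$ holds only at $y_1$ and $V$ only at $y_2$. The world $x$ witnesses the antecedent at $w$, and the consequent fails there.
\end{proof}

\begin{thebibliography}{JMV24}

\bibitem[Bek97]{Bek97} L.~D. Beklemishev, Induction rules, reflection principles, and provably recursive functions, \emph{Ann. Pure Appl. Logic} 85 (1997), 193--242.

\bibitem[BV05]{BV05} L.~D. Beklemishev and A.~Visser, On the limit existence principles in elementary arithmetic and $\Sigma^0_n$-consequences of theories, \emph{Ann. Pure Appl. Logic} 136 (2005), 56--74.

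\bibitem[BV06]{BV06} L.~D. Beklemishev and A.~Visser, Problems in the logic of provability, in \emph{Mathematical Problems from Applied Logic I}, Springer, 2006, 77--136.

\bibitem[Ber90]{Ber90} A.~Berarducci, The interpretability logic of Peano arithmetic, \emph{J. Symbolic Logic} 55 (1990), 1059--1089.

\bibitem[BJJ09]{BJJ09} M.~B\'ilkov\'a, D.~de Jongh and J.~J. Joosten, Interpretability in PRA, \emph{Ann. Pure Appl. Logic} 161 (2009), 128--138.

\bibitem[GJ20]{GJ20} E.~Goris and J.~J. Joosten, Two new series of principles in the interpretability logic of all reasonable arithmetical theories, \emph{J. Symbolic Logic} 85 (2020), 1--25. Preprint version arXiv:1503.09130.

\bibitem[HP93]{HP93} P.~H\'ajek and P.~Pudl\'ak, \emph{Metamathematics of First-Order Arithmetic}, Springer, 1993.

\bibitem[HW17]{HW17} J.~D. Hamkins and W.~H. Woodin, The universal finite set, arXiv preprint, 2017.

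\bibitem[IJ12]{IJ12} T.~F. Icard and J.~J. Joosten, Provability and interpretability logics with restricted realizations, \emph{Notre Dame J. Formal Logic} 53 (2012), 133--154.

\bibitem[JV90]{JV90} D.~de Jongh and F.~Veltman, Provability logics for relative interpretability, in \emph{Mathematical Logic}, Plenum Press, 1990, 31--42.

\bibitem[JMV24]{JMV24} J.~J. Joosten, L.~Mikec and A.~Visser, Feferman interpretability, arXiv:2406.18506, 2024.

\bibitem[KPT91]{KPT91} J.~Kraj\'\i\v cek, P.~Pudl\'ak and G.~Takeuti, Bounded arithmetic and the polynomial hierarchy, \emph{Ann. Pure Appl. Logic} 52 (1991), 143--153.

\bibitem[Pud85]{Pud85} P.~Pudl\'ak, Cuts, consistency statements and interpretations, \emph{J. Symbolic Logic} 50 (1985), 423--441.

\bibitem[Sha88]{Sha88} V.~Yu. Shavrukov, The logic of relative interpretability over Peano arithmetic (in Russian), preprint, Steklov Mathematical Institute, Moscow, 1988.

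\bibitem[Sha97]{Sha97} V.~Yu. Shavrukov, Interpreting reflexive theories in finitely many axioms, \emph{Fund. Math.} 152 (1997), 99--116.

\bibitem[Sol76]{Sol76} R.~M. Solovay, Provability interpretations of modal logic, \emph{Israel J. Math.} 25 (1976), 287--304.

\bibitem[Vis90]{Vis90} A.~Visser, Interpretability logic, in \emph{Mathematical Logic}, Plenum Press, 1990, 175--209.

\bibitem[Vis91]{Vis91} A.~Visser, The formalization of interpretability, \emph{Studia Logica} 50 (1991), 81--105.

\bibitem[Vis98]{Vis98} A.~Visser, An overview of interpretability logic, in \emph{Advances in Modal Logic}, vol.~1, CSLI Publications, 1998, 307--359.

\bibitem[Woo11]{Woo11} W.~H. Woodin, A potential subtlety concerning the distinction between determinism and nondeterminism, in \emph{Infinity: New Research Frontiers}, Cambridge University Press, 2011, 119--129.

\end{thebibliography}

\end{document}
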